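# The spectral gap and mixing time of the multi-species ASEP on a ring

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the asymmetric simple exclusion process (ASEP) on a ring of $L$ sites, with $m_j$ particles of species $j=1,\dots,n$ and any fixed asymmetry. We prove that its spectral gap has order $L^{-2}\sqrt{\min(m_1,m_n)}$, uniformly in the number of species and their densities. This establishes the dynamical exponent $z=3/2$ predicted by Gwa–Spohn and Kim for one species, and by Arita–Kuniba–Sakai–Sawabe for many. For boundedly many species, we also show that the mixing time has the order of the inverse gap and that there is no cutoff. For one species this proves a conjecture of Lacoin and Peres, previously known only under total asymmetry.

## 1. Introduction

Let $L\ge3$ and $n\ge2$, and let $m=(m_1,\dots,m_n)$ be positive integers with sum $L$. Each site of $\mathbb Z/L\mathbb Z$ carries a colour, and colour $j$ occurs $m_j$ times. Neighbouring colours $\alpha\beta$ become $\beta\alpha$ at rate $1$ if $\alpha>\beta$, and at rate $q\in[0,1)$ if $\alpha<\beta$. Any two unequal rates reduce to these by reflection and a time change. The case $n=2$ is the usual one-species ASEP.

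Let $\operatorname{gap}(m)$ be the minimum of $-\operatorname{Re}E$ over the nonzero eigenvalues $E$ of the generator. Let $d(t)$ be the total variation distance to stationarity at time $t$, maximised over initial states. Put $t_{\rm mix}(\varepsilon)=\inf\{t:d(t)\le\varepsilon\}$.

### Previous results

For one species at fixed density, Bethe ansatz calculations [GS, Ki, GM] produce an eigenvalue with real part of order $L^{-3/2}$. They do not prove that no eigenvalue lies closer to the imaginary axis. Arita, Kuniba, Sakai and Sawabe [AKSS] deduced $z=3/2$ for many species from this prediction and from their Conjecture 3.1. That conjecture says that $\operatorname{gap}(m)$ is the smallest gap among the one-species projections. For the symmetric process, $q=1$, it follows from [CLR].

For one species, comparison with the symmetric process, which goes back to Fill [Fi], gives only $\operatorname{gap}\ge cL^{-2}$. The best sharp result is due to Schmid and Sly [SS] and concerns $q=0$. With $k$ particles of one species, the mixing time has order $L^2\min(k,L-k)^{-1/2}$ and there is no cutoff. They also bound the coalescence time of two second class particles on this scale, which yields a lower bound on the gap at $q=0$. Their proofs use last passage percolation, which is unavailable for $q>0$. They record the mixing statement for $q>0$ as a conjecture of Lacoin, and of Peres for $k=L/2$.

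Scaling limits of the height function are known for $q=0$ [BL, BLL], and recently for all $q<1$ by work of Aggarwal, Corwin and Schmid [ACS]. The latter paper lists the mixing conjecture as open.

### New results

Put $\gamma=1-q$, $\tau_k=L^2/\sqrt k$ and $k_*=\min(m_1,m_n)$. Fix $\bar q<1$. Throughout, $0\le q\le\bar q$, and $c,C$ denote positive constants depending only on $\bar q$.

**Theorem 1.** For all $L$, $n$, $m$ and $t\ge0$,
$$\frac{c}{\tau_{k_*}}\le \operatorname{gap}(m)\le\frac{C}{\tau_{k_*}},\qquad \tfrac12e^{-Ct/\tau_{k_*}}\le d(t)\le C\min(n,k_*)\,e^{-ct/\tau_{k_*}}.$$

This has the following consequences.

1. If $m_1$ and $m_n$ are of order $L$, then $\operatorname{gap}(m)\asymp L^{-3/2}$, however many species there are.
2. Conjecture 3.1 of [AKSS] holds in every sector up to a factor depending only on $\bar q$.
3. For bounded $n$, $t_{\rm mix}(\varepsilon)\asymp\tau_{k_*}\log(1/\varepsilon)$ uniformly in $\varepsilon\le1/4$. In particular there is no cutoff. The case $n=2$ is the Lacoin–Peres conjecture.
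4. The biased card shuffle on the ring, $n=L$, mixes in time of order $L^2$, without cutoff.

We also prove that the predicted eigenvalue exists. Let $s(v)=\sqrt{2(v+i\pi)}$, taken in the first quadrant. Let $v_*$ be the unique real solution of
$$\int_{\mathbb R}\log(1+e^{v-s^2/2})\,ds=4\pi\operatorname{Im}s(v),$$
and put
$$C_*=\tfrac23\operatorname{Im}\big(s(v_*)^3\big)-\frac1{2\pi}\int_{\mathbb R}s^2\log(1+e^{v_*-s^2/2})\,ds .$$
Numerically $C_*\approx13.0$, in agreement with the constant $2\times6.509\ldots$ of [Ki, GM].

**Theorem 2.** For all large $k$ and all $L\ge2k$, with $\rho=k/L$, the $k$-particle ASEP has nonzero eigenvalues
$$E^\pm=\gamma\Big[\pm2\pi i(1-2\rho)L^{-1}-C_*\sqrt{\rho(1-\rho)}\,L^{-3/2}\Big]+O(L^{-2}).$$

We do not prove that $E^\pm$ attain the gap exactly, nor the exact equality in Conjecture 3.1 of [AKSS].

### Method

Section 2 proves Theorem 2 and a bound on current fluctuations, by a rigorous version of the functional Bethe ansatz of [PM]. Completeness of the Bethe ansatz is not needed.

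The main work is to exclude all slower modes, which we do by coupling. We represent the dynamics by a random affine permutation, using the Hecke algebra structure of [AR, Bu]; see also [BP]. Given this permutation, Gärtner's exponential transform [Ga] has an explicit expectation. This gives an approximate variational formula, in the spirit of [ACH], which replaces last passage percolation.

We use the formula to trap arbitrary configurations between two stationary ones. Comparison with stationary processes at nearby densities is an idea taken from [BS]. With positive probability, the second class particles between the two then gather and sort themselves, and we show that this forces exact coalescence. The only specialised result used without proof is Martin's description of the two-species stationary measure [Ma].

Reflecting the ring and reversing the order of the colours preserves the dynamics and all our couplings. For one species we may therefore assume $k\le L/2$. The phrase "for large $k$" is always uniform in $L\ge2k$ and $q\le\bar q$.

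## 2. A slow eigenvalue

Put $\rho=k/L$, $\chi=\rho(1-\rho)$ and $\sigma^2=L\chi\in[k/2,k]$. For $g\ne0$, consider functions on $\{x\in\mathbb Z^k:x_1<\dots<x_k<x_1+L\}$ satisfying
$$f(x_2,\dots,x_k,x_1+L)=g\,f(x_1,\dots,x_k).\tag{1}$$
On this space let $\mathcal L_g$ be the ASEP generator, and let $S_g$ shift all particles by one. Thus $\mathcal L_g$ is the usual generator with jumps across one edge weighted by $g^{\pm1}$, and $S_g^L=g^k$.

Let $\mathcal C$ be a smooth simple curve in $\mathbb C$ that agrees with the positively oriented real line outside a compact set. Let $b_0\ne-1$ be such that $1+b_0e^{-s^2/2}$ has a continuous logarithm on $\mathcal C$ vanishing at both ends. For $b$ near $b_0$, set
$$I_j(b)=\frac1{2\pi}\int_{\mathcal C}s^j\log(1+be^{-s^2/2})\,ds .$$
We will use two fixed choices of $(\mathcal C,b_0)$.

**Proposition 3.** There is a disc about $b_0$ on which, for large $k$, there are holomorphic functions $\mu,\Pi,E$ of $b$ with the following properties. For $g=e^\mu$, the matrices $\mathcal L_g$ and $S_g$ have a common eigenvector with eigenvalues $E$ and $e^\Pi$. In particular $L\Pi-k\mu\in2\pi i\mathbb Z$. Uniformly on the disc,
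$$\sigma\mu=I_0+O(\sigma^{-1}),\qquad L\Pi-k\mu=iI_1+O(\sigma^{-1}),$$
$$E=\gamma\big[\rho^2\mu+(1-2\rho)\Pi+\sigma L^{-2}I_2+O(L^{-2})\big].$$
If $b_0=0$, all three functions vanish at $b=0$.

*Proof.* **Step 1: construction.** Let $r=k/(L-k)\le1$ and
$$\phi(u)=\Big(\frac ru\Big)^k\Big(\frac{1+u}{1+r}\Big)^L .$$
Let $\Gamma$ be the Jordan curve $u=re^{is/\sigma}$, where $s\in\mathcal C$ and $|\operatorname{Re}s|\le\pi\sigma$. On $\Gamma$ we have $\phi=e^{-iks/\sigma}(1-\rho+\rho e^{is/\sigma})^L$, the characteristic function of a standardised binomial variable. Hence
$$|\phi|\le Ce^{-c|s|^2},\qquad|\phi-e^{-s^2/2}|\le C\sigma^{-1}e^{-c|s|^2}.$$

Fix $\bar q<q_1<q_2<1$, and allow complex $q$ with $|q|<q_1$. Let $V$ be holomorphic with small supremum norm on the annulus $q_2<|u|/r<1/q_2$. For $b$ near $b_0$, the function
$$\omega=\log(1+b\phi e^{-V})$$
is single valued near $\Gamma$, with the branch close to the given one. Its coefficients $\omega_j=\frac1{2\pi i}\oint_\Gamma\omega\,u^{-j-1}du$ satisfy $|\omega_j|\le C\sigma^{-1}r^{-j}e^{C|j|/\sigma}$. The same bound holds for their Lipschitz constants in $V$. Therefore the map
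$$V\longmapsto\sum_{j\ne0}\frac{q^{|j|}}{1-q^{|j|}}\,\omega_ju^j$$
has norm and Lipschitz constant $O(\sigma^{-1})$ on a small fixed ball. It has a fixed point $V=O(\sigma^{-1})$, holomorphic in $(b,q)$. For this $V$, on $\Gamma$,
$$|\omega|\le C|\phi|,\qquad\omega=\log(1+be^{-s^2/2})+O(\sigma^{-1}e^{-c|s|^2}).$$
Define
$$\mu=\omega_0,\qquad\Pi=\frac1{2\pi i}\oint_\Gamma\frac{\omega\,du}{1+u},\qquad E=\frac{\gamma}{2\pi i}\oint_\Gamma\frac{\omega\,du}{(1+u)^2}.$$
With $y=u/(1+u)$, these are the integrals of $\omega$, $y\omega$ and $\gamma y(1-y)\omega$ against $ds/(2\pi\sigma)$. The stated asymptotics follow from
$$y(1-y)=\rho^2+(1-2\rho)y-(y-\rho)^2,\qquad y-\rho=\frac{\chi(e^{is/\sigma}-1)}{1-\rho+\rho e^{is/\sigma}}.$$
The last denominator is harmless, since its $L$th power is a factor of $\phi$.

The existence of a common eigenvector is the vanishing of certain minors, which are holomorphic in $(b,q)$. So it suffices to prove it for fixed $L$, $k$ and $b\ne0$, and all sufficiently small $q\neq0$.

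**Step 2: the Bethe polynomial.** Write $\omega=\mu+\omega_++\omega_-$. Here $\omega_+$ is holomorphic inside $\Gamma$ and vanishes at $0$, while $\omega_-$ is holomorphic outside $\Gamma$ and vanishes at $\infty$. Put
$$R(u)=\exp\sum_{j\ge0}\omega_+(q^ju),\qquad\hat Q(u)=\exp\sum_{j\ge0}\omega_-(u/q^j).$$
The fixed point equation says that $e^{V(u)}=R(qu)\hat Q(u/q)$. Hence
$$gR(u)\hat Q(u)=R(qu)\hat Q(u/q)+b\phi(u).\tag{2}$$
Since $R$ has no zeros inside $\Gamma$, this equation continues $\hat Q$ holomorphically to $\mathbb C\setminus\{0\}$. Near $0$, the function $Q=u^k\hat Q$ satisfies $|Q(u)|\le C(|q|^k|Q(u/q)|+1)$, so it is bounded when $q$ is small. Thus $Q$ is a monic polynomial of degree $k$. Its roots $u_1,\dots,u_k$ lie inside $\Gamma$.

At $q=0$ the roots are zeros of $1+b\phi$, so they differ from $0$ and $-1$. They are distinct, since the only critical point of $\phi$ other than $-1$ is $r$, where $1+b\phi=1+b\ne0$. The coefficients of $Q$ are continuous in $q$, so these properties persist for small $q$.

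**Step 3: the eigenvector.** Put $z_j=(1+qu_j)/(1+u_j)$. Evaluating (2) at $u_j$ and at $qu_j$, and eliminating $R(qu_j)$, gives
$$(-1)^{k-1}z_j^L\prod_{l\ne j}(u_j-qu_l)=g\prod_{l\ne j}(u_l-qu_j).$$
These equations imply (1), on all of $\mathbb Z^k$, for
$$f(x)=\sum_{\pi\in S_k}\operatorname{sgn}(\pi)\prod_{i<j}(u_{\pi(j)}-qu_{\pi(i)})\prod_iz_{\pi(i)}^{x_i}.$$
The identity $z_1z_2+q-(1+q)z_2=-\gamma\frac{u_1-qu_2}{(1+u_1)(1+u_2)}$ gives the exclusion condition
$$f(\dots,x+1,x+1,\dots)+qf(\dots,x,x,\dots)=(1+q)f(\dots,x,x+1,\dots).$$
Hence $\mathcal L_gf=\sum_j(z_j+q/z_j-1-q)f$ and $S_gf=(\prod_jz_j)f$.

We have $e^{\omega_-(u)}=\prod_l\frac{u-u_l}{u-qu_l}$. Cauchy's formula gives $\Pi=-\omega_-(-1)$ and $E=-\gamma\omega_-'(-1)$. So the two eigenvalues are $E$ and $e^\Pi$.

Finally, at $q=0$ the value $f(1,\dots,k)$ is a nonzero multiple of the Vandermonde determinant of the distinct numbers $u_j/(1+u_j)$. So $f\ne0$ for small $q$. ∎

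*Proof of Theorem 2.* Take $b=e^v$. Choose an S-shaped curve $\mathcal C$ that has the zero $s(v_*)$ of $1+e^{v_*-s^2/2}$ on its right and $\overline{s(v_*)}$ on its left. Every other zero is to lie on the same side as it does for the real line. The argument principle gives the required logarithm. Integration by parts and the residue theorem give, for real $v$ near $v_*$,
$$I_j(e^v)=\frac1{2\pi}\int_{\mathbb R}s^j\log(1+e^{v-s^2/2})\,ds-\frac2{j+1}\operatorname{Im}\big(s(v)^{j+1}\big).$$
For $j=0$, the right side increases from $-\infty$ to $\infty$ with positive derivative. So $v_*$ exists, is unique, and is a simple zero. At $v_*$ we have $I_1=-2\pi$ and $I_2=-C_*$.

By Rouché's theorem, $\mu(b)=0$ for some $b=e^{v_*}+O(\sigma^{-1})$. There $g=1$ and $\Pi=-2\pi i/L$. The eigenvector is therefore nonconstant, so $E\ne0$. Proposition 3 gives $E^-$, and complex conjugation gives $E^+$. ∎

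Let $\Delta_k$ be the asymptotic variance, per unit time, of the net number of jumps across one edge. The following bound also follows from the exact formula in [DM].

**Corollary 4.** For large $k$, $\Delta_k\le Ck^{3/2}/L^2$.

*Proof.* Take $\mathcal C=\mathbb R$ and $b_0=0$. By continuity, $L\Pi=k\mu$. Since $I_0'(0)\ne0$, we may regard $E$ as a holomorphic function of $\mu$ on $|\mu|<c/\sigma$. There $E=\gamma\chi\mu+O(\sigma/L^2)$. Near $\mu=0$ this is the Perron eigenvalue of $\mathcal L_{e^\mu}$, so $\Delta_k=E''(0)$. Apply Cauchy's estimate. ∎

**Corollary 5.** $\operatorname{gap}(m)\le C/\tau_{k_*}$.

*Proof.* Merging adjacent colours gives a Markov projection, whose eigenvalues belong to the original spectrum [AKSS]. So it suffices to treat one species with $k=k_*$. Theorem 2 covers large $k$, and bounded $L$ is trivial.

Now fix $k$ and let $L\to\infty$. Write $\mathcal L=\mathcal L_1$ and $S=S_1$, and put $t=\varepsilon L^2$ and $j=\lfloor\gamma t\rfloor$. At least $c_kL^k$ configurations have all spacings at least $L/(2k)$. From each of them, with probability at least $c_kt^{-k/2}$, the particles never meet and each is displaced by exactly $j$. For small $\varepsilon$, this follows from the local limit theorem and the invariance principle for bridges.

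Fix $\varepsilon=\varepsilon(k)$ so small that $\operatorname{tr}(S^{-j}e^{t\mathcal L})\ge2$. Since $S$ commutes with $\mathcal L$, we get $\sum_{E\ne0}e^{t\operatorname{Re}E}\ge1$.

On the other hand, unitary triangularisation and Jensen's inequality give
$$\sum_Ee^{t\operatorname{Re}E/2}\le\operatorname{tr}e^{t(\mathcal L+\mathcal L^*)/4}\le C_k.$$
For the last step, $\mathcal L+\mathcal L^*$ generates symmetric exclusion. For that process, the probability that $k$ given sites are occupied is at most the product of their occupation probabilities [Li, Ch. VIII]. So return probabilities are at most $(Ck/\sqrt t)^k$.

Combining the two bounds gives $1\le C_ke^{-t\operatorname{gap}/2}$. ∎

## 3. Two couplings and an exact formula

Until the last paragraphs of Section 7 we assume $q>0$. All constants remain uniform as $q\to0$.

We lift the ring to $\mathbb Z$. A *colouring* is a map $\xi:\mathbb Z\to[-\infty,\infty]$. It is *regular* if $\xi(x),\xi(y)$ always compare in the same way as $\xi(x+L),\xi(y+L)$. A *configuration* is a $\{0,1\}$-valued colouring $\eta$. A *height function* for it is a map $H:\mathbb Z\to\mathbb Z$ with $H(x-1)-H(x)=\eta(x)$. A jump from $x$ to $x+1$ raises $H(x)$ by one, and the reverse jump lowers it by one.

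For $i\in\mathbb Z/L\mathbb Z$, define three operations acting simultaneously on all edges $(x,x+1)$ with $x\equiv i$:

- $\mathsf u_i$ puts the larger colour on the right;
- $\mathsf d_i$ puts the larger colour on the left;
- $\mathsf s_i$ swaps the two colours.

All three commute with nondecreasing recolourings. On heights, $\mathsf u_i$ and $\mathsf d_i$ preserve the pointwise order, and $\mathsf s_iH\le\mathsf u_iH$.

**The basic map of duration $t$.** Each $i$ rings at rate $1+q$ during $[0,t]$. At each ring a coin selects $\mathsf u_i$ with probability $1/(1+q)$, and $\mathsf d_i$ otherwise. On periodic colourings this is the ASEP.

**The Hecke map of duration $t$.** Let $T_i$ be the Markov kernel that applies $\mathsf s_i$ with probability $q$, and $\mathsf u_i$ otherwise. On regular colourings, and on heights of periodic configurations, the generator of the basic map is $\sum_i(T_i-1)$. There the $T_i$ satisfy the affine Hecke relations: $T_i^2=(1-q)T_i+q$, the braid relations, and commutation for nonadjacent indices. These are the usual identities on two or three sites [AR].

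The affine symmetric group is generated by the $L$-periodic adjacent transpositions $s_i$ of $\mathbb Z$. Its elements satisfy $w(x+L)=w(x)+L$. For a reduced word $w=s_{i_\ell}\cdots s_{i_1}$, let $T_w$ apply $T_{i_1},\dots,T_{i_\ell}$ in this order. By the relations, $T_w$ depends only on $w$, and every product of the $T_i$ is a convex combination of the $T_w$. So there is a random affine permutation $W_t$ with
$$e^{t\sum_i(T_i-1)}=\mathbb E\,T_{W_t}.$$
The Hecke map samples $W_t$ and a uniform reduced word for it. For each letter $i$ it tosses one coin, and applies $\mathsf s_i$ with probability $q$ and $\mathsf u_i$ otherwise.

Both random maps act on all colourings at once and commute with nondecreasing recolourings. Their outputs have the same law on any one regular colouring, and on the height function of any one periodic configuration.

Given $W_t=w$ and a height function $H$ of $\eta$, set
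$$G(y,x)=\#\{i\le y:w(i)>x\},\qquad f_x(y)=H(y)+G(y,x).$$
For $A\subset\mathbb Z$, set
$$Z_x(A)=\sum_{y\in A}\eta(y)\,q^{f_x(y)-\min f_x}.$$

**Lemma 6.** Suppose $\eta$ has a density in $(0,1)$ at each of $\pm\infty$. Let $H_t,\eta_t$ be the images under the Hecke map. Conditionally on $W_t=w$:

(a) $H_t(x)\le\min f_x$.

(b) $\mathbb E\,q^{H_t(x)}=\sum_y(\eta(y)-\eta(y+1))\,q^{f_x(y)}$. This is at most $q^{\min f_x}Z_x(\mathbb Z)$.

(c) $\mathbb P(\eta_t(x)=1)\le Z_x([w^{-1}(x),\infty))$ and $\mathbb P(\eta_t(x)=0)\le Z_x((-\infty,w^{-1}(x)))$.

*Proof.* Apply a reduced word to the colouring $\xi(x)=-x$. Every letter finds the larger colour on the left, so it swaps regardless of its coin. Hence the step height $(y-\cdot)_+$ is sent deterministically to $G(y,\cdot)$.

For (a), replace every $\mathsf s_i$ by $\mathsf u_i$, and use $H\le H(y)+(y-\cdot)_+$.

For (b), check the four local configurations at an updated edge $(x,x+1)$. The expected new value of $q^{H(x)}$ is always
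$$q^{H(x-1)}+q\cdot q^{H(x+1)}-q\cdot q^{H(x)}.$$
Thus $\mathbb E\,q^{H_t}$ is a linear function of $q^H$, of finite range. Summation by parts gives
$$q^{H(x)}=\sum_y(\eta(y)-\eta(y+1))\,q^{H(y)}q^{(y-x)_+}.$$
Evolving each term proves (b).

For (c), use
$$\gamma\,\eta(x)q^{H(x)}=q^{H(x)}-q^{H(x-1)},\qquad\gamma(1-\eta(x))q^{H(x)}=q^{H(x-1)}-q\cdot q^{H(x)}.$$
The image of the step at $y$ occupies $x$ exactly when $y\ge w^{-1}(x)$. So $\mathbb E[\eta_t(x)q^{H_t(x)}]$ is the part of the sum in (b) with $y\ge w^{-1}(x)$. Likewise $\mathbb E[(1-\eta_t(x))q^{H_t(x)}]$ is the remaining part. Now apply (a). ∎

## 4. The shape of $G$

With $j$ particles the uniform measure is stationary, and the mean current per edge is $J_j=\gamma j(L-j)/(L(L-1))$. Put $v_j=\gamma(L-2j)/(L-1)$ and $\beta=\gamma t/(L(L-1))$. Then
$$J_{j+a}t=J_jt+av_jt/L-\beta a^2.\tag{3}$$

Let $\bar H$ and $\operatorname{osc}(\eta)$ be the average and the oscillation of the periodic function $H(x)+jx/L$. Always $\operatorname{osc}\le j$. In stationarity $\mathbb E\operatorname{osc}^2\le Cj$, by Doob's inequality for sampling without replacement.

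Define $U(\eta)=\lim_{t\to\infty}(\mathbb E_\eta[\bar H_t-\bar H_0]-J_jt)$. Then
$$\bar H_t+U(\eta_t)-J_jt\ \text{ is a martingale},\qquad|U(\eta)|\le\operatorname{osc}(\eta)+\mathbb E\operatorname{osc}.\tag{4}$$
For the bound, place $H$ between two vertical translates of a stationary height function, and use monotonicity of the basic map.

In stationarity, the increment of this martingale over time $t$ has variance exactly $\Delta_jt$. So Corollary 4 gives, for large $k$, $k/3\le j\le5k/3$ and $H_0(0)=0$,
$$\mathbb E\sup_x|H_t(x)+jx/L-J_jt|^2\le Ck(1+t/\tau_k).\tag{5}$$

For the function $G$ associated with $W_t$, define
$$\Lambda_j(x)=\min_y\,[G(y,x)-j(y-x)/L].$$

**Lemma 7.** For every $\varepsilon>0$ there is $R$ with the following property. For every $\theta>0$, all sufficiently large $k$, all $j\in[k/2,3k/2]$ and all $t\le\theta\tau_k$,
$$\mathbb P\Big(\sup_x|\Lambda_j(x)-J_jt|>R\sqrt{(1+\theta)k}\Big)\le\varepsilon .$$

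*Proof.* Put $\Sigma=R\sqrt{(1+\theta)k}/9$. Apply the Hecke map to stationary heights $H^i$ with $i=j-1,j,j+1$ particles, chosen independently of the map. Let $\mathcal A$ be the event that
$$|H^i_s(x)+ix/L-J_is|\le\Sigma$$
for these $i$, all $x$, and $s\in\{0,t\}$. By (5), $\mathbb P(\mathcal A)\ge1-\varepsilon/2$ if $R$ is large.

Put $\tilde G=G(y,x)-J_jt-j(y-x)/L$ and $z=(y-x+v_jt)/L$. Lemma 6(a) gives $G(y,x)\ge H_t^i(x)-H_0^i(y)$. Since $\beta\le\Sigma$ for large $k$, (3) shows that on $\mathcal A$
$$\tilde G\ge-2\Sigma,\qquad\tilde G\ge|z|-3\Sigma\qquad\text{for all }x,y.\tag{6}$$
This gives the lower bound on $\Lambda_j$.

For the upper bound, condition on $(W_t,H_0^j)$. Suppose that (6) and the bound on $H_0^j$ hold, but $\Lambda_j(x)>J_jt+9\Sigma$ for some $x$. Averaging this with the second inequality in (6) gives $\tilde G\ge3\Sigma+|z|/2$ for this $x$ and all $y$. By Lemma 6(b),
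$$\mathbb E\,q^{H^j_t(x)+jx/L-J_jt}\le Ckq^{2\Sigma}.$$
By Markov's inequality, $\mathcal A$ then has conditional probability at most $Ckq^\Sigma$. This tends to zero. ∎

## 5. Trapping between stationary configurations

Put $\delta=4\lceil\sqrt k\rceil$.

**Lemma 8.** For every $\varepsilon>0$ there is $K\ge1$ such that the following holds for large $k$ and $t\in[K\tau_k,2K\tau_k]$. Let $j\in\{k-\delta,k\}$, and let $\eta,\eta'$ be any periodic configurations with $j$ and $j+\delta$ particles. Under the Hecke map, $\mathbb P(\eta_t\le\eta_t')\ge1-\varepsilon$.

*Proof.* Put $a=\delta/4$. Let $y_1$ and $y_2$ attain $\Lambda_{j+a}(0)$ and $\Lambda_{j+3a}(0)$. Testing $\Lambda_{j+2a}(0)$ at both points gives
$$a(y_2-y_1)/L\ge2\Lambda_{j+2a}(0)-\Lambda_{j+a}(0)-\Lambda_{j+3a}(0).$$
By (3) and Lemma 7, with probability at least $1-\varepsilon/2$ the right side is at least $(2\gamma K-4R\sqrt{1+2K})\,a$. Here $R$ does not depend on $K$. Choose $K$ so that this forces $y_2-y_1\ge3L$, and condition on such a $w$.

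Define
$$\kappa(y,x)=G(y,x)-G(y-L,x)=\#\{x'\in(x,x+L]:w^{-1}(x')\le y\}.$$
This is nondecreasing in $y$, nonincreasing in $x$, and invariant under shifting both arguments by $L$. Minimality gives $\kappa(y_1+L,0)\ge j+a$ and $\kappa(y_2,0)\le j+3a$.

Put $y_*=y_1+2L$, and let $f,f'$ correspond to $\eta,\eta'$. For $0<x\le L$ we obtain
$$f_x(y)-f_x(y-L)=\kappa(y,x)-j\ge a\qquad(y\ge y_*),\tag{7}$$
$$f'_x(y)-f'_x(y+L)=j+4a-\kappa(y+L,x)\ge a\qquad(y\le y_*).\tag{8}$$

Let $X=\{x\in(0,L]:w^{-1}(x)\le y_*\}$. Then $|X|=\kappa(y_*,0)\le2k$. We show that, with high probability, $\eta'_t$ fills $X$ and $\eta_t$ vanishes on the rest of the period.

By (8) and Lemma 6(c), the expected number of holes of $\eta_t'$ in $X$ is at most $Ck^2q^a$.

Again by Lemma 6(c), the expected number of particles of $\eta_t$ in $(0,L]\setminus X$ is at most
$$\sum_{y>y_*}\eta(y)\sum_{x\in(0,L]:\,w^{-1}(x)\le y}q^{f_x(y)-\min f_x}.$$
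Take $y\in[y_*+lL,y_*+(l+1)L)$ with $l\ge0$. The $r$th point from the right in the inner sum has $\kappa(y,x)\ge r-1$. By (7), its exponent is at least $la+\max(a,r-1-j)$. So the inner sum is at most $Ckq^{(l+1)a}$, and the total is at most $Ck^2q^a$.

Both bounds tend to zero. ∎

Fix a continuous $1$-periodic function $\psi$ with values in $[0,1]$, equal to $0$ on $[-0.3,0.3]$ and to $1$ on $[0.4,0.6]$. Consider periodic configurations $\eta^-\le\eta^+$ with $k-\delta$ and $k+\delta$ particles. Call the pair *$B$-good* if:

- they differ only at sites of $(0.45L,0.55L)+L\mathbb Z$;
- the height function of $\eta^+$ with $H(0)=0$ satisfies $|H(y)+(k+\delta)y/L-B\sqrt k\,\psi(y/L)|\le\sqrt k$ for all $y$.

**Lemma 9.** For every $B$ there is $c_B>0$ such that, for large $k$, a stationary pair $\eta^-\le\eta^+$ is $B$-good with probability at least $c_B$.

*Proof.* Martin [Ma, Theorem 1.1] shows that the stationary pair can be sampled as follows. Choose independent uniform subsets of the ring, consisting of $k-\delta$ *arrivals* and $k+\delta$ *services*. Process the arrivals one by one. An arrival takes the service at its own site if one is available. Otherwise it scans the available services cyclically in a fixed direction, accepting each with probability $1-q$, until it accepts one. Then $\eta^+$ is the set of services and $\eta^-$ is the set of used services.

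Let $Y(y)$ be the number of arrivals minus the number of services in $(0,y]$. Fix a continuous $\varphi$ supported in $[0.45,0.55]$, with $\varphi(0.48)=1$ and $\varphi(0.52)=-1$.

The centred counting functions of the two sets, divided by $\sigma$, converge to independent Brownian bridges as $k\to\infty$. The Brownian bridge has full support. So with probability bounded below in terms of $B$, the services satisfy the height condition and
$$|Y(y)+2\delta y/L-20\sqrt k\,\varphi(y/L)|\le\sqrt k\qquad(0\le y\le L).$$

On this event, let $x$ be a site outside $(0.45L,0.55L)$. The arc going right from $0.52L$ to $x$ has at least $\sqrt k$ more arrivals than services. So does the arc going left from $0.48L$ to $x$. Whichever the scanning direction, at least $\sqrt k$ arrivals must pass $x$. A service at $x$ therefore remains unused with probability at most $q^{\sqrt k}$. A union bound over at most $2k$ services finishes the proof. ∎

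## 6. Coalescence inside a good pair

**Proposition 10.** There is $B$ such that the following holds for large $k$. Let $(\eta^-,\eta^+)$ be $B$-good, and let $\eta,\eta'$ be periodic $k$-particle configurations lying between $\eta^-$ and $\eta^+$. Then the basic map of duration $\tau_k$ merges $\eta$ and $\eta'$ with probability at least $1/2$.

We first enlarge the pair. Obtain $\zeta^+$ from $\eta^+$ by adding $\delta$ particles in $(0.4L,0.45L)$. Obtain $\zeta^-$ from $\eta^-$ by deleting $\delta$ particles in $(0.55L,0.6L)$. Make these changes periodically. For large $k$, goodness guarantees that the required holes and particles exist.

Put $M=2\delta$. The sites where $\zeta^-$ and $\zeta^+$ differ are called *second class particles*. There are $2M$ per period, all in $(0.4L,0.6L)+L\mathbb Z$.

Let $H^\pm$ be the heights of $\zeta^\pm$, with $H^\pm(0)=0$, and let $N_t=H_t^--H_t^+$. A second class particle at $x$ at time $t$ is said to be in *slot* $N_t(x)$. Thus the slots number these particles from left to right. The *label* of a particle is its initial slot.

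Give label $l$ the colour $-l$. Give the particles of $\zeta^-$ the colour $+\infty$, and the holes of $\zeta^+$ the colour $-\infty$. This colouring is regular.

The configuration consisting of $\zeta^-$ and the labels at most $l$ has initial height
$$F^l=\max(H^-,H^++l).$$
Let $\Phi^l$ be the number of labels at most $l$ that are in slots greater than $l$ at time $t$. Then
$$\Phi^l=F^l_t(x)-H_t^-(x)\quad\text{whenever }N_t(x)=l.$$
The value $N_t(x)$ is the number of positive labels at sites $\le x$, minus the number of nonpositive labels at sites $>x$. So the $\Phi^l$ are functions of the regular colouring at time $t$. Their joint law is therefore the same under the basic and Hecke maps.

**Lemma 11.** For every $\varepsilon>0$ there is $B$ such that, for large $k$, there is $t\le\tau_k$ for which every $B$-good pair satisfies
$$\mathbb P\big(\Phi^0=0,\ \Phi^M\ge M-\delta/2\big)\ge1-\varepsilon .$$

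*Proof.* We use the Hecke map.

**Step 1: estimates on $f_x$.** Each $H\in\{H^+,H^-,F^0,F^M\}$ satisfies
$$|H(y)+ky/L-B\sqrt k\,\psi(y/L)|\le C_0\sqrt k\,(1+|y|/L),\tag{9}$$
with an absolute constant $C_0$. Take $R$ from Lemma 7 for error $\varepsilon/14$, and set
$$A=100\max(2R,\,C_0,\,1/(1-\bar q)),\qquad B=8A,\qquad a=\lceil A\sqrt k\rceil .$$
Choose $t$ so that $\beta a=1/10$. Then $t\le\tau_k$, and $a\ge M$. Put
$$g_x(y)=\frac{G(y,x)-J_kt-k(y-x)/L}{a},\qquad z=\frac{y-x+v_kt}{L}.$$
Apply Lemma 7 to $j=k+ia$ for $|i|\le3$, and use (3). With probability at least $1-\varepsilon/2$,
$$\Big|\min_y(g_x(y)-iz)+\frac{i^2}{10}\Big|\le0.01\qquad\text{for all }x\text{ and }|i|\le3.$$
Condition on such a $w$.

The cases $i=\pm1$ give $g_x(y)\ge|z|-0.11$ for all $y$. For $|i|\le2$, comparison with the cases $i\pm1$ shows that a minimiser for $i$ satisfies
$$|z-i/5|\le0.12,\qquad g_x(y)\le0.65 .$$
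For every $x$, one of these five minimisers lies within $0.22L$ of $L\mathbb Z$. There $\psi(y/L)=0$.

Put $x_0=\lfloor v_kt\rfloor$, and normalise $f_x$ as
$$\hat f_x(y)=\frac{f_x(y)+kx/L-J_kt}{a}=\frac{H(y)+ky/L}{a}+g_x(y).$$
For $x\in[x_0,x_0+L]$ we have $|z-y/L|\le1$. By (9) and the preceding bounds, for each of the four heights,
$$-2\le\min\hat f_x\le1,\qquad\hat f_x(y)\ge\frac{|y|}{2L}-2+4\psi(y/L).\tag{10}$$
At $x=x_0$ we have $|z-y/L|\le1/L$. The minimiser for $i=0$ gives $\min\hat f_{x_0}\le0.03$, while $\hat f_{x_0}(y)\ge0.99|y|/L-0.13$. Hence
$$f_{x_0}(y)-\min f_{x_0}\ge\frac{a|y|}{3L}\qquad(|y|\ge0.3L).\tag{11}$$

**Step 2: $\Phi^0=0$.** The functions $H^+,H^-,F^0$ agree on $[-0.4L,0.4L]$. By (11), they have the same value $h_*=\min f_{x_0}$. Subtract the corresponding formulas of Lemma 6(b). The terms with $|y|<0.3L$ cancel, so
$$\mathbb E\big[q^{H_t^\pm(x_0)}-q^{F_t^0(x_0)}\big]\le Ckq^{a/10}q^{h_*}.$$

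The difference $F_t^0(x)-H_t^-(x)$ counts nonpositive labels to the right of $x$. The difference $F_t^0(x)-H_t^+(x)$ counts positive labels at or to the left of $x$. Both are nonnegative. Also $F_t^0(x_0)\le h_*$ by Lemma 6(a). So the variable in brackets is either $0$ or at least $\gamma q^{h_*}$.

Thus, with probability at least $1-Ckq^{a/10}$, the three heights agree at $x_0$. Then $N_t(x_0)=0$ and $\Phi^0=0$.

**Step 3: $\Phi^M$ is large.** Write $f^M$ and $f^\pm$ for the functions associated with $F^M$ and $H^\pm$. Let $x\in[x_0,x_0+L]$. There are three ranges of $y$.

- For $y\le0.4L$, we have $F^M(y)\ge H^-(y)+M$.
- For $y\ge0.6L$, we have $F^M(y)\ge H^+(y)+2M$.
- In between, $\psi(y/L)=1$, so (10) gives $f^M_x(y)\ge f_x^-(y)\ge\min f_x^-+M$.

By Lemma 6(a), it follows that
$$\min f^M_x\ge\min\big(H_t^-(x)+M,\ H_t^+(x)+2M\big).\tag{12}$$

By (10), $Z_x(\mathbb Z)\le Ck$. So Lemma 6(b) and Markov's inequality give
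$$F_t^M(x)\ge\min f_x^M-\delta/2,\tag{13}$$
except with probability $Ckq^{\delta/2}$.

Both $F_t^M(x)$ and $\min f_x^M$ are nonincreasing in $x$. By (10), the latter takes at most $2k$ values on $[x_0,x_0+L]$. It therefore suffices to check (13) at the right end of each level set. So (13) holds on the whole interval, except with probability $Ck^2q^{\delta/2}$.

On the event of Step 2, $N_t(x_0)=0$ and $N_t(x_0+L)=2M$. Hence $N_t(x)=M$ for some $x$ in the interval. At this $x$ the right side of (12) equals $H_t^-(x)+M$. Then (13) gives $\Phi^M\ge M-\delta/2$. ∎

*Proof of Proposition 10.* Take $B$ and $t$ from Lemma 11, with $\varepsilon$ to be chosen at the end. We now use the basic map.

Let $\mathcal F$ be generated by the ring times and the trajectory of $(\zeta^-,\zeta^+)$. Coins tossed at edges joining two second class particles do not affect this trajectory. Given $\mathcal F$, they are therefore independent, with their original law.

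A configuration between $\zeta^-$ and $\zeta^+$ is a $\{0,1\}$-configuration on the slots. Given $\mathcal F$, it evolves by a fixed sequence of updates at slot edges $(l,l+1)$ modulo $2M$, each with a fresh coin. Let $h$ be its height function on the slots, and put $e(l)=\mathbb E[q^{h(l)}\mid\mathcal F]$. An update at $l$ acts by
$$e(l)\longmapsto\frac{e(l-1)+q\,e(l+1)}{1+q}.\tag{14}$$

**Step 1: the slot edge $(0,1)$ is rarely updated.** For $F^0$, initially $e(l)=\min(1,q^{-l})$. This is the minimum of two functions fixed by (14), so it is superharmonic for (14). Each update preserves superharmonicity and can only decrease $e$.

Once the edge $(0,1)$ has been updated, we therefore have $e(0)\le2q/(1+q)$ at all later times. In that case
$$\mathbb P(\Phi^0\ge1\mid\mathcal F)\ge1-e(0)\ge\gamma/2.$$
Let $\mathcal E$ be the event that this edge is never updated by time $t$ and that $\Phi^M\ge M-\delta/2$. By Lemma 11, $\mathbb P(\mathcal E^c)\le C\varepsilon$.

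**Step 2: comparison on a segment.** Consider the dynamics on slots $1,\dots,2M$, omitting updates at the edge $(0,1)$ modulo $2M$. On $\mathcal E$ this is the true dynamics.

Describe an $M$-particle configuration by its *depth* $D$. For $l\le M$, let $D(l)$ count the particles in slots $\le l$. For $l\ge M$, let it count the holes in slots $>l$. Thus $D$ is a fixed function minus $h$. It is $1$-Lipschitz, nondecreasing up to $M$, and nonincreasing afterwards.

Run three copies with the same coins, starting from
$$D^0=0,\qquad D^1(l)=(\delta-|l-M|)_+,\qquad D^2(l)=M-|l-M|.$$
Initially $\eta$ and $\eta'$ have holes in the first $\delta$ slots and particles in the last $\delta$. So their depths stay between $D^0$ and $D^1$. It suffices to show that, with probability at least $1/2$, $\mathcal E$ holds and $D^0=D^1$ at time $t$.

The copy $D^2$ corresponds to $F^M$, so $D^2\le\delta/2$ at time $t$ on $\mathcal E$. Initially $D^1=\max(D^0,D^2-\delta)$. By monotonicity, $D^1\ge\max(D^0,D^2-\delta)$ at all times.

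Consider
$$X(l)=q^{-D^1(l)}-q^{-D^0(l)}-q^{\delta-D^2(l)}.$$
It is initially nonpositive. Since (14) is linear with nonnegative coefficients, $\mathbb EX(l)\le0$ at time $t$. Also $X(l)\ge-q^{-D^0(l)}$ always. Splitting the expectation according to $\mathcal E$ gives
$$(q^{-1}-1)\,\mathbb P\big(D^1(l)\ne D^0(l),\ \mathcal E\big)\le q^{\delta/2}+\mathbb E\big[q^{-D^0(l)};\mathcal E^c\big].\tag{15}$$

**Step 3: conclusion.** Depth functions correspond to partitions in an $M\times M$ box, of size $|D|=\sum_lD(l)$. The probability measure proportional to $q^{|D|}$ is invariant under every update, so it dominates $D^0$. Since the number of partitions grows subexponentially,
$$\mathbb P(|D^0|\ge j)\le Cq^{j/2}.$$

If $D(l)\ge i$, then $|D|\ge i^2$. Hence
$$\mathbb E\,q^{2-2D^0(l)}\le1+C\sum_{i\ge2}q^{(i-2)^2/2}\le C.$$
Multiplying (15) by $q$ and applying Cauchy–Schwarz gives
$$\mathbb P\big(D^1(l)\ne D^0(l),\ \mathcal E\big)\le C(q^{\delta/2}+\sqrt\varepsilon).$$

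If $D(M\pm r)>0$, then $|D|>r$. Suppose that $D^0(M-r)=D^0(M+r)=0$ and that $D^1=D^0$ on $[M-r,M+r]$. Then both vanish outside this interval, so they agree everywhere. The total failure probability is therefore at most
$$C\varepsilon+Cq^{r/2}+Cr(q^{\delta/2}+\sqrt\varepsilon).$$
Choose $r$ large, then $\varepsilon$ small, and finally $k$ large. ∎

## 7. Proof of Theorem 1

We need a cruder estimate for bounded $k$.

**Lemma 12.** For $1\le k\le L/2$, any two periodic $k$-particle configurations merge under the basic dynamics in expected time at most $CkL^2$.

*Proof.* Suppose $\eta,\eta'$ differ at $2j$ sites per period. Run also the processes started from $\eta\wedge\eta'$ and $\eta\vee\eta'$, which have $k-j$ and $k+j$ particles. Let $\vartheta$ be the first ring at an edge where $\eta,\eta'$ read $10$ and $01$, in either order. At time $\vartheta$ two discrepancies disappear.

Before $\vartheta$, the auxiliary processes remain the minimum and maximum of the original two. The two pairs also have the same total displacement. Add the martingales (4) for the original processes, and subtract those for the auxiliary ones. By (3), up to and including time $\vartheta$, the increment of the result is
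$$-\frac{2\gamma j^2t}{L(L-1)}+O(k).$$
Optional stopping gives $\mathbb E\vartheta\le CkL^2/j^2$. Sum over $j$. ∎

**Proposition 13.** There are $K,K',c_1>0$, depending only on $\bar q$, with the following property. Let $1\le k\le L/2$ and $s\in[K\tau_k,2K\tau_k]$. Apply a Hecke map of duration $s$, followed by an independent basic map of duration $K's$. Then any two given periodic configurations with $k$ particles, or with $k$ holes, merge with probability at least $c_1$.

*Proof.* By symmetry it suffices to treat $k$ particles. Take $B$ from Proposition 10 and $c_B$ from Lemma 9. Take $K$ from Lemma 8 with $\varepsilon=c_B/8$.

For large $k$, apply the Hecke map also to an independent stationary pair $\eta^-\le\eta^+$. The image of this pair is stationary, so it is $B$-good with probability at least $c_B$. By four applications of Lemma 8, the images of both given configurations lie between the two images of the pair, except with probability $c_B/2$. Proposition 10 then gives merging with probability at least $c_B/4$, for any $K'\ge1$.

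For the finitely many remaining $k$, use Lemma 12 and Markov's inequality, and take $K'$ large. ∎

*Proof of Theorem 1.* A state $\xi$ is determined by its $n-1$ projections $\mathbf 1\{\xi>j\}$. For each projection, let $k$ be the smaller of its numbers of particles and holes. Then $k\ge k_*$. Say that the projection has *level* $i\ge0$ if
$$4^ik_*\le k<4^{i+1}k_*.$$
At most $8\cdot4^i\min(n,k_*)$ projections have level $i$. Proposition 13 applies to all of them with $s=2^{-i}K\tau_{k_*}$.

Fix an integer $r$ with $(1-c_1)^r\le1/8$. For each level $i$ in turn, apply $r(i+1)$ independent copies of the corresponding map from Proposition 13. The composite map realises the multi-species ASEP over a total time of at most
$$(1+K')K\,r\,\tau_{k_*}\sum_{i\ge0}(i+1)2^{-i}\le Cr\tau_{k_*}.$$

Apply it to two arbitrary states. Every map commutes with the projections, so projections that have merged stay merged. The two states therefore fail to merge with probability at most
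$$8\min(n,k_*)\sum_{i\ge0}4^i(1-c_1)^{r(i+1)}\le16\min(n,k_*)(1-c_1)^r.$$
So the laws at time $t$ from any two initial states are within $C\min(n,k_*)e^{-ct/\tau_{k_*}}$ in total variation. The constants are uniform in $q\in(0,\bar q]$, and the bound extends to $q=0$ by continuity. This proves the upper bound on $d(t)$.

An eigenfunction $f$ with eigenvalue $E\ne0$ has stationary mean zero. Hence $|e^{tE}|\,\|f\|_\infty\le2d(t)\|f\|_\infty$, which gives
$$d(t)\ge\tfrac12e^{-t\operatorname{gap}(m)}.$$
Letting $t\to\infty$ yields $\operatorname{gap}(m)\ge c/\tau_{k_*}$. Corollary 5 gives the upper bound on the gap, and with it the lower bound on $d(t)$. ∎
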